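\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\Hs}{\mathcal H}
\newcommand{\Ht}{\widetilde{\mathcal H}}
\newcommand{\Ns}{\mathcal N}
\newcommand{\As}{\mathcal A}
\newcommand{\Ks}{\mathcal K}
\newcommand{\Ls}{\mathcal L}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fe}{\mathfrak e}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Log}{Log}

\theoremstyle{plain}
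\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[The intersection form on parabolic Higgs moduli spaces]{The intersection form on parabolic $\PGL_n$- and $\SL_n$-Higgs moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the rank of the intersection form on generic character varieties of a punctured curve, and on the corresponding moduli spaces of strongly parabolic Higgs bundles, in every rank, genus and parabolic type. For $\PGL_n$, it is a root multiplicity of a Kac--Moody algebra in genus $0$, it equals $1$ in genus $1$, and it vanishes in higher genus. This proves a conjecture of Hausel on topological $L^2$ cohomology. For $\SL_n$, further classes appear in genus $1$ only, and we count them by a closed formula. The proof reduces the problem to full flags by Springer theory and then treats each character of the group of $n$-torsion line bundles separately, using quiver varieties for the trivial character and Higgs bundles on cyclic covers for the others.
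\end{abstract}
\maketitle

\section{Introduction}\label{S:intro}
Consider a compact Riemann surface $C$ of genus $g\ge0$ with $k\geq1$ marked points. Let $n\ge2$, and let $\mathcal C_1,\dots,\mathcal C_k\subset\GL_n(\CC)$ be generic semisimple conjugacy classes (see \S\ref{S:char}). The multiplicities of their eigenvalues form a $k$-tuple $\mu=(\mu^1,\dots,\mu^k)$ of partitions of $n$. The \textit{character variety with fixed determinant}
\begin{equation}\label{eq:X}
X_\mu=\Bigl\{A_j,B_j\in\SL_n,\ M_i\in\mathcal C_i\ \Big|\ \prod_{j=1}^g[A_j,B_j]\prod_{i=1}^kM_i=1\Bigr\}\Big/\PGL_n
\end{equation}
is smooth and affine. The group $\Gamma\simeq(\ZZ/n)^{2g}$ acts on it, multiplying $A_j$ and $B_j$ by $n$-th roots of unity, and the orbifold $X_\mu/\Gamma$ is the $\PGL_n$-character variety. For a space $T$ we write
$$I(T):=\im\bigl(H^*_c(T,\CC)\to H^*(T,\CC)\bigr).$$
Since $X_\mu$ is affine, $I(X_\mu)$ lies in the middle degree, and its dimension is the rank of the \textit{intersection form} on middle homology.

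The interest in this number comes from Hodge theory: it bounds from below the dimension of the space of $L^2$ harmonic forms for any complete metric. Segal and Selby \cite{SS} used this bound to produce the harmonic forms on monopole moduli spaces predicted by $S$-duality. In 1995, Hitchin asked for the $L^2$ harmonic forms on moduli spaces of Higgs bundles (see \cite[Problem 1.1]{HauS}), and he later showed that they can occur only in the middle degree \cite{Hit}. The topological part of his question is to compute $I$.

Hausel \cite[\S5]{HauS} conjectured the answer for all $g$ and $\mu$. To state it, consider the star-shaped graph with $k$ legs, and the vector $v_\mu$ with entry $n$ at the central vertex and entries $n-\mu^i_1,\ n-\mu^i_1-\mu^i_2,\dots$ along the $i$-th leg. Let $\mult(v_\mu)$ be the dimension of the corresponding root space of the Kac--Moody algebra of this graph. For $g\ge1$ the conjecture is to be read on the $\PGL_n$-variety, since on the $\GL_n$-variety a factor $(\CC^*)^{2g}$ forces the form to vanish. Our first result is that the conjecture holds.

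\begin{theorem}\label{thm:intro}
For every $n\geq 2$ and all generic semisimple classes of type $\mu$,
$$\dim I(X_\mu/\Gamma)=\begin{cases}\mult(v_\mu),& g=0,\\ 1,&g=1,\\ 0,&g\ge2.\end{cases}$$
\end{theorem}

For $g\geq2$ and a single central class, this vanishing was proved by Hausel \cite{HauV} in rank $2$ and by Heinloth \cite{Hei} in all ranks; see also \cite[\S4.5]{HRV}. When $g=0$ and $X_\mu$ is a surface, the form is given by an affine Cartan matrix; its relation to quiver varieties in this case is discussed in \cite{DFY}.

Hitchin's question concerns $\SL_n$, and our main result, Theorem \ref{thm:main}, describes all of $I(X_\mu)$ as a representation of $\Gamma$. It shows that $I(X_\mu)=0$ for $g\ge2$, while for $g=1$ the nontrivial characters of $\Gamma$ do contribute. For example, if $g=1$ and all the classes are regular, then
\begin{equation}\label{eq:regular}
\dim I(X_\mu)=\sum_{m\mid n}\frac{J_2(m)}{m}\left(\frac{n!}{((n/m)!)^m}\right)^{k},
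\end{equation}
where $J_2(m)$ is the number of elements of order $m$ in $(\ZZ/m)^2$.

\medskip
\noindent\textbf{Outline of the paper and method of proof.}
In \S\ref{S:setup}, we use the $\CC^*$-action on a space of $\lambda$-connections to replace $X_\mu$ by a moduli space of strongly parabolic Higgs bundles. Springer theory then reduces the problem to full flags, provided that $I$ is computed as a representation of $W=(S_n)^k$.

The $\Gamma$-invariant part is treated in \S\ref{S:trivial}. We bound it from above by the pure part of the cohomology, which we identify with the cohomology of a quiver variety by combining theorems of Mellit \cite{MelP,MelC} and of McGerty and Nevins \cite{MN}. The idea that curious duality exchanges the pure part with the middle cohomology goes back to \cite{HRV}. It is also used by Schiffmann and Vasserot \cite{SV} in their proof of the purity conjecture for a central class.

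In \S\ref{S:nontrivial}, we let the residues of the Higgs field vary, and show that the part of $I$ belonging to a nontrivial character is induced from Higgs bundles on a cyclic cover of $C$. This is a form of the endoscopic method of Ng\^o \cite{Ngo}, which was developed for parabolic Hitchin systems by Yun \cite{Yun}, and for $\SL_n$ by Hausel and Pauly \cite{HP} and by Maulik and Shen \cite{MS}. We need it in genus $1$, at nilpotent residues and $W$-equivariantly, so we derive the required statement from Ng\^o's support theorem and a calculation given in Appendix \ref{App}.

\medskip
\noindent\textbf{Further remarks.}
For $n=2$ and $n=3$, formula \eqref{eq:regular} gives $1+3\cdot2^{k-1}$ and $1+16\cdot 6^{k-1}$. The second summands can be compared with the non-invariant cohomology computed by Gothen and Oliveira \cite{GO} from the $\CC^*$-fixed locus. Our results are topological: they produce $L^2$ harmonic forms, but we do not address whether there are others.

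\section{Character varieties and parabolic Higgs bundles}\label{S:setup}

\subsection{Character varieties and the main result}\label{S:char}
Following \cite{HLV1}, we call semisimple classes $\mathcal C_1,\dots,\mathcal C_k$ \textit{generic} if $\prod_i\det\mathcal C_i=1$ and, for $0<n'<n$, no choice of $n'$ eigenvalues of each class (counted with multiplicity) has total product $1$. Let $\widehat X_\mu$ be defined as in \eqref{eq:X}, but with $A_j,B_j\in\GL_n$. It is smooth \cite[\S2.1]{HLV1}, and
\begin{equation}\label{eq:GLSL}
\widehat X_\mu=\bigl(X_\mu\times(\CC^*)^{2g}\bigr)/\Gamma .
\end{equation}
Cohomology has complex coefficients throughout. A subscript $\kappa$ denotes the isotypic part for a character $\kappa$ of $\Gamma$.

For $m\mid n$, let $\mathcal D_m(\mu)$ be the set of $k$-tuples of matrices with nonnegative integer entries, in which the $i$-th matrix has row sums $\mu^i_1,\mu^i_2,\dots$ and has $m$ columns, each of sum $n/m$. The group $\ZZ/m$ acts by rotating the columns of all $k$ matrices simultaneously. Let $N_m(\mu)$ be the number of \textit{free} orbits. By M\"obius inversion,
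\begin{equation}\label{eq:Nm}
N_m(\mu)=\frac1m\sum_{j\mid\gcd(m,\mu)}\mathrm{mob}(j)\prod_{i=1}^k\bigl\langle h_{\mu^i/j},\,(h_{n/m})^{m/j}\bigr\rangle .
\end{equation}
Here $\mathrm{mob}$ is the M\"obius function, $\gcd(m,\mu)$ is the greatest common divisor of $m$ and all the $\mu^i_j$, and the bracket is the Hall pairing of complete symmetric functions.

\begin{theorem}\label{thm:main}
Let $n\ge2$, and let the classes be generic of type $\mu$.
\begin{enumerate}[label=(\roman*), leftmargin=2pc]
\item The dimension of $I(X_\mu)^\Gamma$ is $\mult(v_\mu)$ if $g=0$, is $1$ if $g=1$, and is $0$ if $g\ge2$.
\item If $\kappa$ has order $m>1$, then the dimension of $I(X_\mu)_\kappa$ is $N_m(\mu)$ if $g=1$, and is $0$ if $g\ge2$.
\end{enumerate}
In particular, for $g=1$ the intersection form of $X_\mu$ has rank $\sum_{m\mid n}J_2(m)N_m(\mu)$.
\end{theorem}

Part (i) is Theorem \ref{thm:intro}. Adding a marked point with the class $\{1\}$ preserves genericity and changes none of $X_\mu$, $\mult(v_\mu)$ and $N_m(\mu)$. We therefore assume from now on that
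\begin{equation}\label{eq:keven}
k\text{ is even and }k\ge4 .
\end{equation}

\subsection{Moduli spaces of Higgs bundles}\label{S:higgs}
Let $D=p_1+\dots+p_k$ be the divisor of marked points and $K$ the canonical bundle. Fix a line bundle $L$ of degree $e$ coprime to $n$. We denote by $\Ns$ the moduli space of stable pairs $(E,\theta)$ of rank $n$ with
$$\theta\colon E\to E\otimes K(D),\qquad \det E\simeq L,\qquad \tr\theta=0.$$
Up to isomorphism it depends only on $e$, and $\Gamma=\Jac(C)[n]$ acts on it by tensor product. Write $\fg=\mathfrak{sl}_n$ and $G=\PGL_n$, and let $\ft\subset\fg$ be the diagonal subalgebra.

\begin{lemma}\label{lem:smooth}
The residue map $\Ns\to[\fg/G]^k$ is smooth.
\end{lemma}
\begin{proof}
Let $\fe$ be the sheaf of traceless endomorphisms of $E$. The relative deformation complex is $[\fe(-D)\to\fe\otimes K]$, with differential $[\theta,\cdot]$. By Serre duality, its second hypercohomology is dual to the space of sections of $\fe$ commuting with $\theta$. This space is zero by stability.
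\end{proof}

Let $\Hs_\mu$ parametrize points of $\Ns$ together with a flag in each $E_{p_i}$, with graded pieces of dimensions $\mu^i_1,\mu^i_2,\dots$, such that the residue of $\theta$ preserves the flag and acts by zero on the graded pieces. This is the moduli space of stable \textit{strongly parabolic Higgs bundles} for small parabolic weights.

\noindent\textbf{Notation:} When all $\mu^i=(1^n)$, we omit the subscript $\mu$, and we set $d=\dim X$. Let $R$ be the ring of polynomial functions on $\ft^k$, with linear functions in degree $2$. It is generated by the differences $x_{ij}-x_{ij'}$ of coordinates. Sending such a difference to $c_1(\ell_{ij}\otimes\ell_{ij'}^{-1})$ defines homomorphisms from $R$ to $H^*(\Hs)$, $H^*(X)$ and $H^*(\widehat X)$. Here $\ell_{ij}$ is the $j$-th graded piece of the flag at $p_i$, or the $j$-th eigenline of $M_i$. Finally, $W_\mu\subset W=(S_n)^k$ is the Young subgroup of type $\mu$.

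The map $\Hs\to\Ns$ is the pullback of the product of $k$ Springer resolutions. Hence $W$ acts on the direct image of the constant sheaf, and thus on $I(\Hs)$, commuting with $\Gamma$. We normalize this action so that $R\to H^*(\Hs)$ is equivariant.

\begin{proposition}\label{prop:springer}
As representations of $\Gamma$, we have $I(\Hs_\mu)\simeq\Hom_{W_\mu}(\sgn,I(\Hs))$.
\end{proposition}
\begin{proof}
Let $P\subset G$ be a parabolic subgroup with Weyl group $W_P$. By \cite{BM}, the direct image of the constant sheaf under $T^*(G/P)\to\fg$ is, up to a shift, the part of the Springer sheaf on which $W_P$ acts by the sign character. Pull this isomorphism back to $\Ns$. The maps from $\Hs$ and $\Hs_\mu$ to $\Ns$ are proper, so the claim follows by taking the image of $H^*_c(\Ns,\cdot)\to H^*(\Ns,\cdot)$.
\end{proof}

\begin{remark}\label{rem:elliptic}
Let $g=1$. A stable pair with zero residues has $\theta=0$, since $\theta$ is then a traceless endomorphism of the pair. By \cite{At}, there is exactly one such point in $\Ns$. Proposition \ref{prop:springer}, with all $\mu^i=(n)$, shows that $\sgn$ occurs exactly once in $I(\Hs)$, and that it lies in $I(\Hs)^\Gamma$. The fibre $\Phi\subset\Hs$ over this point is a product of $k$ flag varieties. By Lemma \ref{lem:smooth}, its normal bundle is $T^*\Phi$, so $\Phi\cdot\Phi=\pm(n!)^k$. Thus $[\Phi]$ is a nonzero element of $I(\Hs)^\Gamma$.
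\end{remark}

\subsection{Comparison of the two moduli spaces}
\begin{proposition}\label{prop:compare}
Given generic classes of type $\mu$, there are an integer $e$ coprime to $n$ and a $\Gamma$-equivariant isomorphism $H^*(X_\mu)\simeq H^*(\Hs_\mu)$ which takes $I(X_\mu)$ onto $I(\Hs_\mu)$. If the classes are regular, then any $e$ coprime to $n$ may be used, and the isomorphism commutes with the maps from $R$.
\end{proposition}
\begin{proof}
Write the distinct eigenvalues of $\mathcal C_i$ as $\exp(-2\pi\sqrt{-1}\,s_{ij})$, and put $e=-\sum\mu^i_js_{ij}\in\ZZ$. A prime $l$ dividing $e$ and all the $\mu^i_j$ would give a choice of eigenvalues, with multiplicities $\mu^i_j/l$, contradicting genericity. So $e$ is coprime to $\gcd(\mu)$. Changing the $s_{ij}$ by integers changes $e$ by an arbitrary multiple of $\gcd(\mu)$. We can therefore make $e$ coprime to $n$, and for regular classes we can give it any value.

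The determinant local system is the same at all points of $X_\mu$. Extend it to a logarithmic connection $(L,\nabla_L)$ with residues $\sum_j\mu^i_js_{ij}$; then $\deg L=e$. Let $\mathcal X\to\CC$ be the moduli space of stable logarithmic $\lambda$-connections with determinant $(L,\lambda\nabla_L)$, equipped with flags of type $\mu$ which are preserved by the residues, the action on the graded pieces being by $\lambda s_{ij}$.

The fibre $\mathcal X_0$ is $\Hs_\mu$. For $\lambda=1$, the residues are semisimple and non-resonant, they determine the flags, and genericity makes every such connection irreducible. The Riemann--Hilbert correspondence thus identifies $\mathcal X_1$ with $X_\mu$ as a complex manifold, matching the graded pieces of the flags with the eigenspaces of the monodromy.

The family $\mathcal X\to\CC$ is smooth, because its obstruction space is again dual to the space of traceless endomorphisms of a stable object. Rescaling the $\lambda$-connection gives a $\CC^*$-action covering the standard action on $\CC$. Its fixed locus is closed in the zero fibre of the Hitchin map, so it is compact. Every orbit has a limit at $0$: without flags this is the Langton-type theorem of \cite[\S5]{Lan} (see also \cite{dCFH}), and forgetting the flags is proper. For such a family, the restriction $H^*(\mathcal X)\to H^*(\mathcal X_\lambda)$ is an isomorphism for all $\lambda$ \cite[Appendix B]{HLV1}.

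This gives an isomorphism compatible with $\Gamma$ and $R$. On homology, it is realized by moving compact cycles from $\mathcal X_0$ to a nearby fibre and then applying the $\CC^*$-action. Both steps preserve intersection numbers, so $I$ is preserved.
\end{proof}

\section{Contribution of the trivial character}\label{S:trivial}
In this section we compute the representation $I(\Hs)^\Gamma$ of $W$ and prove Theorem \ref{thm:main}(i).

\subsection{Quiver varieties and the generating function}
Let $U\subset\ft^k$ be the open set of those $s=(s_{ij})$ for which $s_{i1},\dots,s_{in}$ are distinct for each $i$ and, for $0<n'<n$, no choice of $n'$ of them for each $i$ has total sum zero. For $s\in U$, let $\mathcal O_i\subset\fg$ be the adjoint orbit with eigenvalues $s_{ij}$, and set
$$Q=\Bigl\{a_j,b_j\in\mathfrak{gl}_n,\ u_i\in\mathcal O_i\ \Big|\ \sum_{j=1}^g[a_j,b_j]+\sum_{i=1}^ku_i=0\Bigr\}\Big/G .$$
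This is a smooth affine quiver variety of dimension $d+2g$, for the star-shaped quiver with $g$ loops at the centre \cite[\S2.2]{HLV1}. Using the end of one leg as a framing vertex, we may regard it as a Nakajima quiver variety. The eigenlines of the $u_i$ define a homomorphism $R\to H^*(Q)$.

Let $\widetilde H_\lambda$ denote the modified Macdonald polynomials, and let $a$ and $l$ be the arm and leg lengths of a box. Following \cite{HLV1}, we define
\begin{gather*}
\Omega(z,w)=\sum_\lambda\ \prod_{\square\in\lambda}\frac{(z^{2a+1}-w^{2l+1})^{2g}}{(z^{2a+2}-w^{2l})(z^{2a}-w^{2l+2})}\ \prod_{i=1}^k\widetilde H_\lambda(\mathbf x_i;z^2,w^2),\\
\HH_\mu(z,w)=(z^2-1)(1-w^2)\Bigl\langle\Log\Omega(z,w),\ \prod_{i=1}^kh_{\mu^i}(\mathbf x_i)\Bigr\rangle,
\end{gather*}
where $\Log$ is the plethystic logarithm. The function $\HH_\mu$ is symmetric in $z$ and $w$ \cite{HLV1}, and it is a polynomial \cite{MelI}. The next theorem lists the known results that we use. In it, $P_c$ is the compactly supported Poincar\'e polynomial and $\mathsf W$ is the weight filtration.

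\begin{theorem}\label{thm:known}
For generic regular classes and for $s\in U$, the following hold.
\begin{enumerate}[label=(\roman*), leftmargin=2pc]
\item \cite{MelP,HLV1} $P_c(\widehat X,t)=t^{d+2g}\,\HH(-1,t)$ and $P_c(Q,t)=t^{d+2g}\,\HH(0,t)$. The variety $Q$ has no odd cohomology.
\item \cite{MelC} All weights in $H^*(\widehat X)$ are even, and for all $j$ and all $l\geq0$,
$$\mathrm{Gr}^{\mathsf W}_{d+2g-2l}H^j(\widehat X)\simeq\mathrm{Gr}^{\mathsf W}_{d+2g+2l}H^{j+2l}(\widehat X).$$
\item \cite{MN} The map $R\to H^*(Q)$ is surjective.
\item \cite[Corollary 11.2]{Nak} If $g=0$, the intersection form on $H_d(Q)$ is definite.
\item \cite{Let,Bal} Let $W$ act on $H^*(Q)$ by relabelling the eigenvalues and transporting cohomology along $U$, so that $R\to H^*(Q)$ is equivariant. If $g=0$, then $\dim\Hom_{W_\mu}(\sgn,H^d(Q))=\HH_\mu(0,0)$ for all $\mu$.
\item \cite{HLV2,HauK} If $g=0$, then $\HH_\mu(0,\sqrt q)$ is the Kac polynomial of $v_\mu$, and its constant term is $\mult(v_\mu)$.
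\end{enumerate}
\end{theorem}

Parts (iii) and (iv) are usually stated at complex moment map parameter zero. They pass to $Q$ by scaling this parameter, as in the proof of Proposition \ref{prop:compare}. In (iii), the tautological bundles are sums of eigenlines twisted by the inverse of the framing line. Their Chern classes come from $R$, because the product of the eigenlines of $u_i$ does not depend on $i$.

Part (v) rests on the method of \cite{HLV3}. In the references it is stated for Schur functions: replacing $h_\mu$ by $s_\nu$ in $\HH_\mu(0,\sqrt q)$ gives, up to the factor $q^{d/2}$, the graded multiplicity in $H_c^*(Q)$ of the irreducible representation indexed by the transpose of $\nu$. Our form follows by Young's rule and Poincar\'e duality.

\begin{lemma}\label{lem:order}
The dimension of $H^d(Q)$ is $1$ if $g=1$, and is $0$ if $g\ge2$.
\end{lemma}
\begin{proof}
By Theorem \ref{thm:known}(i) and Poincar\'e duality, this dimension is the coefficient of $q^g$ in $\HH(0,\sqrt q)$. At $z=0$ and $w^2=q$, the factor of a box vanishes at $q=0$ to order $(g-1)(2l+1)$ if $a>0$, and to order $(g-1)(2l+1)+l+1$ if $a=0$. Each row has one box with $a=0$. So the term of $\Omega$ indexed by $\lambda$ vanishes to order at least $(g-1)|\lambda|$ plus the number of rows of $\lambda$.

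It follows that every contribution to the degree $n$ part of $\Log\Omega$ has order at least $(g-1)n+2$, except for the linear term with $\lambda=(n)$. That term equals $q^{(g-1)n+1}(q-1)^{-1}\prod_ih_n(\mathbf x_i)$. Hence
$$\HH(0,\sqrt q)=q^{(g-1)n+1}\bigl(1+O(q)\bigr).$$
Since $n\ge2$, the exponent equals $g$ if $g=1$ and exceeds $g$ if $g\ge2$.
\end{proof}

\subsection{The pure part of the cohomology}
For a smooth variety, we write $PH^j=\mathsf W_jH^j$.

\begin{proposition}\label{prop:pure}
Fix $s\in U$. For small $\varepsilon\ne0$, consider the generic regular classes $\mathcal C_i=\exp(\varepsilon^2\mathcal O_i)$.
\begin{enumerate}[label=(\roman*), leftmargin=2pc]
\item The map $R\to PH^*(\widehat X)$ is surjective and has the same kernel as $R\to H^*(Q)$.
\item If $g=0$, then $I(X)=PH^d(X)$.
\end{enumerate}
\end{proposition}
\begin{proof}
On the space of irreducible tuples $(a,b,u)$, let $F_\varepsilon$ be the traceless part of
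$$\varepsilon^{-2}\Bigl(\prod_j[e^{\varepsilon a_j},e^{\varepsilon b_j}]\prod_ie^{\varepsilon^2u_i}-1\Bigr).$$
It is holomorphic in $\varepsilon$, and $F_0=\sum[a_j,b_j]+\sum u_i$ is a submersion to $\fg$. Thus, near $\varepsilon=0$, the quotients $F_\varepsilon^{-1}(0)/G$ form a smooth family with central fibre $Q$.

Choose a relatively compact open subset of $Q$ carrying a basis of $H_*(Q)$, and move it to a nearby fibre. There the product above is a scalar matrix of determinant $1$ close to $1$, so it equals $1$. Exponentiation therefore maps our open set to $\widehat X$, compatibly with the eigenlines. Consequently, an element of $R$ that vanishes on $\widehat X$ vanishes on $Q$. Chern classes are pure, so Theorem \ref{thm:known}(iii) gives
\begin{equation}\label{eq:ineq}
\dim H^*(Q)\le\dim\im\bigl(R\to H^*(\widehat X)\bigr)\le\dim PH^*(\widehat X).
\end{equation}

Put $\hat d=d+2g$. Theorem \ref{thm:known}(ii) identifies $PH^{\hat d-2l}(\widehat X)$ with $\mathrm{Gr}^{\mathsf W}_{\hat d+2l}H^{\hat d}(\widehat X)$. There is no cohomology above degree $\hat d$, and the weights in degree $\hat d$ are at least $\hat d$. Summing over $l$ and using Theorem \ref{thm:known}(i), we find
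$$\dim PH^*(\widehat X)=\dim H^{\hat d}(\widehat X)=\HH(-1,0)=\HH(0,-1)=\dim H^*(Q).$$
So both inequalities in \eqref{eq:ineq} are equalities, which proves (i).

The weights in $H^d_c$ are at most $d$, so $I(X)\subset PH^d(X)$. If $g=0$, then $X=\widehat X$. Moreover, the map constructed above is an orientation-preserving open embedding, because exponentiation is an equivariant bijection $\mathcal O_i\to\mathcal C_i$. By Theorem \ref{thm:known}(iv), the intersection form of $X$ then has rank at least $\dim H^d(Q)$. By (i), this is $\dim PH^d(X)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(i)}
Apply Proposition \ref{prop:compare} to the classes of Proposition \ref{prop:pure}, with an arbitrary $e$ coprime to $n$.

If $g=0$, we obtain that $I(\Hs)$ and $H^d(Q)$ are the same quotient of the degree $d$ part of $R$. They are therefore isomorphic representations of $W$.

If $g\geq1$, then \eqref{eq:GLSL} gives $I(X)^\Gamma\subset PH^d(X)^\Gamma\simeq PH^d(\widehat X)\simeq H^d(Q)$. Combining this with Lemma \ref{lem:order} and Remark \ref{rem:elliptic}, we conclude that
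\begin{equation}\label{eq:invariant}
I(\Hs)^\Gamma\simeq\begin{cases}H^d(Q),&g=0,\\ \CC\,[\Phi]\simeq\sgn,&g=1,\\0,&g\ge2.\end{cases}
\end{equation}
For arbitrary generic classes of type $\mu$, Propositions \ref{prop:compare} and \ref{prop:springer} give
$$I(X_\mu)^\Gamma\simeq\Hom_{W_\mu}(\sgn,I(\Hs)^\Gamma).$$
Theorem \ref{thm:main}(i) now follows from \eqref{eq:invariant} and Theorem \ref{thm:known}(v),(vi). \qed

\section{Contribution of the nontrivial characters}\label{S:nontrivial}
In this section $g\ge1$, the character $\kappa$ has order $m>1$, and $r=n/m$. Under the identification $\Gamma=H_1(C,\ZZ)/n$, the character $\kappa$ defines a connected cyclic \'etale cover $\pi\colon C'\to C$ of degree $m$. Let $\sigma$ generate its Galois group, and put $K'=\pi^*K$ and $D'=\pi^*D$. Our aim is to express $I(\Hs)_\kappa$ through Higgs bundles of rank $r$ on $C'$; see Proposition \ref{prop:induction}.

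\subsection{Varying the residues}\label{S:families}
Let $\Ht$ parametrize points of $\Ns$ with full flags that are merely preserved by the residues. It is the pullback of $k$ copies of the Grothendieck--Springer resolution. By Lemma \ref{lem:smooth}, the ordered eigenvalues of the residues define a smooth map $\Ht\to\ft^k$, with central fibre $\Hs$.

Let $\As$ be the space of traceless characteristic polynomials, together with an ordering of their roots at each $p_i$. It is an affine space, and the Hitchin map $h\colon\Ht\to\As$ is proper. The group $W$ acts on $\As$ by changing the orderings. The Grothendieck--Springer resolution is small over $\fg\times_{\ft/S_n}\ft$, so the direct image of its constant sheaf is the intersection complex of this variety, up to a shift. Hence $Rh_*\CC$ is $W$-equivariant, and over $0\in\ft^k$ this structure gives the action of \S\ref{S:higgs}.

We now repeat the construction on $C'$. Set
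$$\delta=\tfrac12(2g-2+k)\,n(n-r).$$
By \eqref{eq:keven}, $\delta$ is divisible by $n$. Let $L'$ be a line bundle on $C$ of degree $e'=e+\delta$, to be specified in \S\ref{S:spectral}; then $e'$ is coprime to $n$. Let $\Ns'$ be the moduli space of stable rank $r$ pairs on $C'$ with
$$\theta'\colon E'\to E'\otimes K'(D'),\qquad\det\pi_*E'\simeq L',\qquad\tr\pi_*\theta'=0 .$$
Adding full flags at the points of $D'$, we obtain $\Hs'\subset\Ht'$ and a proper map $h'\colon\Ht'\to\As'$ to an affine space. The group $\Gamma$ acts on these moduli spaces through $\pi^*$, commuting with $\sigma$.

Choose points $p_i'$ over $p_i$, and identify $\{1,\dots,n\}$ with $\ZZ/m\times\{1,\dots,r\}$. Give the label $(a,b)$ to the $b$-th eigenvalue at $\sigma^ap_i'$. This defines a map $\As'\to\ft^k$. The composite $\Ht'\to\ft^k$ is smooth, by the proof of Lemma \ref{lem:smooth} with $\fe=\ker(\tr\colon\pi_*\End E'\to\mathcal O_C)$.

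Multiplying a polynomial by its Galois conjugates gives a map over $\ft^k$,
$$\phi\colon\As'\to\As .$$
It is finite, since it is a homogeneous map of cones and only the vertex maps to the vertex.

\noindent\textbf{Notation:} Let $W'=(S_r)^{mk}\subset W$ be the subgroup preserving the first entry of each label. Let $c\in W$ be the shift $(a,b)\mapsto(a+1,b)$ at all $k$ points, and put $H=W'\rtimes\langle c\rangle$. The group $H$ acts on $\As'$, with $c$ acting through $\sigma$, and both $\phi$ and $Rh'_*\CC$ are $H$-equivariant. By \eqref{eq:keven}, $\sgn(c)=1$.

\subsection{Spectral curves with generic residues}\label{S:spectral}
Let $S$ and $S'$ be the total spaces of $K(D)$ and $K'(D')$. A point of $\As$ or $\As'$ defines a spectral curve $Y\subset S$ or $Y'\subset S'$. A subscript $U$ will denote restriction to $U\subset\ft^k$.

Over $U$, the curve $Y$ is integral. Indeed, the trace of a proper factor of the characteristic polynomial would be a logarithmic form whose residues do not sum to zero. Applying this to the image under $\phi$, we see that $Y'$ is integral as well, and maps birationally onto its image in $S$.

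By \cite{BNR}, the fibre of $h$ over a point of $\As_U$ consists of the rank one torsion-free sheaves on $Y$ whose direct image on $C$ has determinant $L$. The line bundles among them form a torsor under
$$\mathrm{Prym}(Y)=\ker\bigl(\mathrm{Nm}\colon\Pic^0(Y)\to\Jac(C)\bigr).$$
They are dense in the fibre, because the compactified Jacobian is irreducible \cite{AIK} and is an \'etale locally trivial fibration over $\Pic^e(C)$.

The norm factors through the Jacobian of the normalization $\widetilde Y$, and $\Pic^0(Y)\to\Jac(\widetilde Y)$ has connected kernel. Hence (cf.\ \cite{HP})
\begin{equation}\label{eq:pi0}
\pi_0(\mathrm{Prym}(Y))=\mathrm{coker}\bigl(H_1(\widetilde Y,\ZZ)\to H_1(C,\ZZ)\bigr).
\end{equation}
The map from $\Gamma=H_1(C,\ZZ)/n$ to this group is the natural surjection. So $\kappa$ factors through \eqref{eq:pi0} exactly when $\widetilde Y\to C$ lifts to $C'$. Let $Z_\kappa\subset\As_U$ be the locus where this happens. The same description applies to the fibres of $h'$, with the norm taken from $Y'$ down to $C$; in that case the lift always exists.

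\begin{lemma}\label{lem:locus}
\begin{enumerate}[label=(\roman*), leftmargin=2pc]
\item The map $\phi$ is injective on $\As'_U$, and $Z_\kappa$ is the disjoint union of the sets $w\,\phi(\As'_U)$ over $w\in W/H$.
\item For a general point of $\As'$, the curve $Y'$ is smooth, and its image $Y$ has $\delta$ nodes and no other singularities. The two preimages of each node lie over distinct points of $C'$.
\end{enumerate}
\end{lemma}
\begin{proof}
A lift of $\widetilde Y\to C$ is the same as a spectral curve $Y'\subset S'$ mapping birationally to $Y$. If lifts exist, they form one orbit of $\sigma$. Each lift distributes the $n$ distinct labelled roots at $p_i$ among the $m$ points above $p_i$, and so defines a coset in $W/W'$. Applying $\sigma$ multiplies this coset on the right by $c^{\pm1}$. Since $\langle c\rangle$ acts freely on $W/W'$, we obtain (i).

For (ii), we may drop the condition on the trace, since translation by $H^0(C,K(D))$ does not change the singularities. As $k\ge2$, Riemann--Roch shows that sections of $K'(D')^{r}$ take arbitrary values on any fibre of $\pi$. By changing the constant term of the equation of $Y'$, we can thus prescribe its values on any $\sigma$-orbit in $S'$. By generic smoothness, for general $Y'$ the curves $\sigma^aY'$ are smooth and pairwise transverse, and no three of them meet.

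The union of these curves is the preimage of $Y$ under the \'etale map $S'\to S$, so $Y$ is nodal. The number of nodes is $p_a(Y)-p_a(Y')=\delta$. Finally, distinct points of $S'=S\times_CC'$ with the same image in $S$ have distinct images in $C'$.
\end{proof}

Let $B$ be the sum of the images in $C$ of the nodes. A rational map from the affine space $\As'$ to $\Pic^\delta(C)$ is constant, so $\mathcal O(B)$ does not depend on the general point. We take $L'=L(B)$.

\subsection{Supports}
By the decomposition theorem \cite{BBD}, the complexes
$$\Ks=(Rh_*\CC)_\kappa\qquad\text{and}\qquad\Ks'=(Rh'_*\CC)_\kappa$$
are direct sums of shifted simple perverse sheaves. To find their supports, we use the following theorem of Ng\^o \cite[\S7.2]{Ngo}. See \cite[\S2]{MS} for its use over $\CC$; the polarizability hypothesis of \cite{Ngo} holds automatically here by \cite{AF}.

\begin{theorem}\label{thm:ngo}
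Let $f\colon T\to A$ be a projective morphism of smooth varieties, with fibres of pure dimension $N$. Let $P\to A$ be a smooth commutative quasi-projective group scheme of relative dimension $N$, acting on $T$ with affine stabilizers. Suppose that, for each $j$, the locus where the affine part of the fibre of $P$ has dimension $j$ has codimension at least $j$. Let $\Gamma$ act through sections of $P$.

If $Z$ is the support of a simple summand of $(Rf_*\CC)_\kappa$, then there is an open set $V\subset A$ meeting $Z$ such that $Z\cap V$ is the support of a direct summand of $(R^{2N}f_*\CC)_\kappa|_V$.
\end{theorem}

\begin{proposition}\label{prop:supports}
Every simple summand of $\Ks'$ has support $\As'$. Every simple summand of $\Ks$ has support $w\,\phi(\As')$ for some $w\in W/H$.
\end{proposition}
\begin{proof}
Since $\Ht$ and $\Ht'$ are smooth over $\ft^k$, their constant sheaves are locally acyclic over $\ft^k$. This property passes to proper direct images and to direct summands. A locally acyclic complex that vanishes over a dense open subset of the base is zero. Hence every support dominates $\ft^k$, and it suffices to work over $U$.

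There we apply Theorem \ref{thm:ngo} to the Prym group schemes. The stabilizers are affine, since a line bundle that fixes a rank one torsion-free sheaf becomes trivial on the normalization. The affine part of $\mathrm{Prym}(Y)$ has dimension $p_a(Y)-g(\widetilde Y)$.

To check the codimension condition, drop the condition on the trace again. The space of all spectral curves then has dimension $p_a(Y)+nk-1$. The anticanonical bundle of $S$ is the pullback of $\mathcal O(D)$. By the standard bound for families of curves of constant geometric genus on a surface \cite[Chapter XXI]{ACG}, such a family of integral spectral curves has dimension at most
$$h^0\bigl(\widetilde Y,K_{\widetilde Y}\otimes K_S^{-1}\bigr)=g(\widetilde Y)+nk-1.$$
This is the required inequality. The same computation applies to $S'$.

The top direct image has as stalks the vector spaces spanned by the irreducible components of the fibres. By \S\ref{S:spectral}, $\Gamma$ permutes these components transitively. A local section of the Prym torsor therefore exhibits the top direct image, locally, as a quotient of the constant sheaf $\CC[\Gamma]$. By \eqref{eq:pi0}, its $\kappa$-part is a rank one local system on $Z_\kappa$ in the case of $h$, and on all of $\As'_U$ in the case of $h'$.

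The support of a direct summand of a rank one local system is open and closed. So each support is an irreducible component of $Z_\kappa$, respectively of $\As'_U$, and Lemma \ref{lem:locus}(i) completes the proof.
\end{proof}

\subsection{The induction formula}
\begin{proposition}\label{prop:induction}
As ungraded representations of $W$, we have $I(\Hs)_\kappa\simeq\Ind_H^WI(\Hs')_\kappa$.
\end{proposition}
\begin{proof}
Let $\mathcal P$ and $\mathcal P'$ be the direct sums of all perverse cohomology sheaves of $\Ks$ and of $\Ks'$. The decomposition of $\mathcal P$ by supports is canonical, so $W$ permutes its terms. By Proposition \ref{prop:supports}, $\mathcal P=\Ind_H^W\mathcal P_1$, where $\mathcal P_1$ is the term with support $\phi(\As')$.

The map $\phi$ is finite and birational onto its image. By Proposition \ref{prop:supports}, both $\mathcal P_1$ and $\phi_*\mathcal P'$ are therefore intermediate extensions of local systems on a dense open subset of $\phi(\As')$. The stalks of these local systems are the $\kappa$-parts of the total cohomology of the fibres of $h$ and of $h'$.

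By Lemma \ref{lem:locus}(ii), Lemma \ref{lem:nodal} identifies these stalks. The correspondence used there is defined in families, so it identifies the local systems. It is also $H$-equivariant. Indeed, over $U$ the groups $W$ and $W'$ only change the labels of the eigenvalues, while applying $\sigma$ to a sheaf on $S'$ does not change its direct image on $S$. Thus $\mathcal P_1\simeq\phi_*\mathcal P'$ as $H$-equivariant perverse sheaves, and
\begin{equation}\label{eq:P}
\mathcal P\simeq\Ind_H^W\phi_*\mathcal P'.
\end{equation}

For a complex $\mathcal F$ on $\As$ or $\As'$, let $I_0(\mathcal F)$ be the image of $H^*_c\to H^*$ for the restriction of $\mathcal F$ to the fibre over $0\in\ft^k$. This functor is additive and commutes with proper direct images. In particular, $I_0(\Ks)=I(\Hs)_\kappa$ and $I_0(\Ks')=I(\Hs')_\kappa$.

The perverse truncations of $\Ks$ are canonical and split. They give a $W$-stable filtration of $I_0(\Ks)$ with associated graded $I_0(\mathcal P)$. Since $W$ is finite, $I_0(\Ks)\simeq I_0(\mathcal P)$. Similarly, $I_0(\Ks')\simeq I_0(\mathcal P')$ as representations of $H$. It remains to apply $I_0$ to \eqref{eq:P}.
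\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(ii)}
On $\Hs'$ the residues are nilpotent, so $\tr\theta'$ is holomorphic. It lies in the space
$$V=\ker\bigl(\tr\colon H^0(C',K')\to H^0(C,K)\bigr),\qquad\dim V=(m-1)(g-1).$$
Adding scalar Higgs fields shows that $\Hs'\simeq V\times\{\tr\theta'=0\}$.

If $g\ge2$, then $V\neq0$, so $I(V)=0$. The K\"unneth formula gives $I(\Hs')=0$. By Propositions \ref{prop:induction}, \ref{prop:springer} and \ref{prop:compare}, we obtain $I(X_\mu)_\kappa=0$.

Now let $g=1$. Write $C=\CC/\Lambda$ and $C'=\CC/\Lambda'$, where $\Lambda'$ is the kernel of $\kappa$ on $\Lambda$, and identify both curves with their Jacobians. The norm map is induced by the identity of $\CC$, and $\pi^*$ by multiplication by $m$. The possible values of $\det E'$ form a torsor $\Xi$ under $\Lambda/\Lambda'\simeq\ZZ/m$. Thus
$$\Hs'=\bigsqcup_{\xi\in\Xi}\Hs'_\xi,$$
where $\Hs'_\xi$ is the full flag space of \S\ref{S:higgs} for the curve $C'$, the divisor $D'$, rank $r$ and determinant $\xi$. If $r=1$, it is a point.

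For $\gamma\in\Lambda$, the element $\gamma/n\in\Gamma$ acts by tensoring with $\gamma/r\in\Jac(C')$, and so translates $\Xi$ by $\gamma$. Hence $\Gamma$ permutes the spaces $\Hs'_\xi$ transitively. Their common stabilizer is $\ker\kappa$, which maps onto $\Jac(C')[r]$. Applying \eqref{eq:invariant} to $C'$, we find
$$I(\Hs')^{\ker\kappa}=\bigoplus_{\xi\in\Xi}\CC\,[\Phi_\xi],$$
where $\Phi_\xi\subset\Hs'_\xi$ is the subvariety of Remark \ref{rem:elliptic}, and $W'$ acts on each summand by $\sgn$. These statements are trivially true if $r=1$. In particular, $I(\Hs')_\kappa$ is a line.

The automorphism $\sigma$ is the translation of $C'$ by a generator of $\Lambda/\Lambda'$. It permutes the subvarieties $\Phi_\xi$, and it translates $\Xi$ by $\pm e'$ times that generator. Since $e'$ is coprime to $m$, it acts on the line $I(\Hs')_\kappa$ by a primitive $m$-th root of unity. As $\sgn(c)=1$, Proposition \ref{prop:induction} gives
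$$I(\Hs)_\kappa\simeq\sgn\otimes\Ind_H^W\psi,$$
where $\psi$ is a faithful character of $H/W'\simeq\ZZ/m$.

By Propositions \ref{prop:compare} and \ref{prop:springer}, $I(X_\mu)_\kappa$ is isomorphic to the space of $W_\mu$-invariants in $\Ind_H^W\psi$. This is the space of functions on
$$W_\mu\backslash W/W'=\mathcal D_m(\mu)$$
that transform under $\ZZ/m$ by $\psi$. Since $\psi$ is faithful, each free orbit contributes one dimension, and the other orbits contribute nothing. The dimension is therefore $N_m(\mu)$, which finishes the proof of Theorem \ref{thm:main}. \qed

\appendix
\section{Compactified Prym varieties of nodal curves}\label{App}
The following calculation is the nodal case of the endoscopic comparison of Hitchin fibres (cf.\ \cite[\S8]{Ngo}). We include a proof because we need the isomorphism to be canonical.

Let $\nu\colon Y'\to Y$ be as in Lemma \ref{lem:locus}(ii), and let $y_j,y_j'$, for $1\le j\le\delta$, be the preimages of the nodes. Let $F$ and $F'$ be the corresponding fibres of $h$ and $h'$. Let $P$ parametrize line bundles $\Ls\in F'$ together with a one-dimensional quotient of $\Ls_{y_j}\oplus\Ls_{y'_j}$ for each $j$. The projection $\beta\colon P\to F'$ is a $(\mathbb P^1)^\delta$-bundle. Since $L'=L(B)$, taking the kernel of the map from $\nu_*\Ls$ to the sum of these quotients defines a morphism $\alpha\colon P\to F$. Both maps are $\Gamma$-equivariant.

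\begin{lemma}\label{lem:nodal}
The map $\beta_*\alpha^*\colon H^*(F)_\kappa\to H^{*-2\delta}(F')_\kappa$ is an isomorphism.
\end{lemma}
\begin{proof}
For $T\subset\{1,\dots,\delta\}$, let $P_T\subset P$ be the locus where the $j$-th quotient is $\Ls_{y_j}$ for all $j\in T$. For $j\notin T$, there are two embeddings $P_{T\cup\{j\}}\to P_T$ over $F$. The first, $\iota_j$, is the inclusion. The second, $\iota_j'$, replaces $\Ls$ by $\Ls(y_j'-y_j)$, takes the fibre at $y'_j$ as the $j$-th quotient, and keeps the other quotients. The differences $\iota_j^*-\iota_j'^*$, with the usual signs, define a complex
$$0\to\CC_F\to\alpha_*\CC_P\to\bigoplus_{|T|=1}\alpha_*\CC_{P_T}\to\bigoplus_{|T|=2}\alpha_*\CC_{P_T}\to\cdots.$$

This complex is exact. Indeed, take a sheaf in $F$ that fails to be locally free exactly at the nodes in $T_0$. By the description of torsion-free sheaves on a nodal curve \cite{OS}, the fibre of $P_T$ over it is empty unless $T\subset T_0$. In that case, the fibre is the set of choices of a branch at each node in $T_0\setminus T$. So $\alpha$ is finite, and the stalk of our complex is the augmented cellular cochain complex of the cube $[0,1]^{T_0}$.

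We obtain a spectral sequence converging to $H^*(F)$, whose first page is formed by the groups $H^*(P_T)$. Let $\eta_j$ be the class of the divisor $P_{\{j\}}$. The line bundle on $F'$ with fibres $\Ls_{y_j}\otimes\Ls_{y_j'}^{-1}$ is topologically trivial, because $Y'$ is connected. Hence
$$H^*(P_T)=H^*(F')\otimes\bigotimes_{j\notin T}\CC[\eta_j]/(\eta_j^2).$$
Both $\iota_j^*$ and $\iota_j'^*$ send $\eta_j$ to zero and fix the other classes $\eta_l$. On $H^*(F')$, the first is the identity, and the second is translation by $\tau_j=\mathcal O(y_j'-y_j)\in\mathrm{Prym}(Y')$.

Translations act on cohomology through the group \eqref{eq:pi0}, which is a quotient of $\Gamma$. The class of $\tau_j$ in this group is the image in $C$ of a path in $Y'$ from $y_j$ to $y_j'$. This loop does not lift to a loop in $C'$, by Lemma \ref{lem:locus}(ii). So $\tau_j$ acts on $H^*(F')_\kappa$ by a scalar $\zeta_j\ne1$.

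The $\kappa$-part of the first page is therefore the tensor product of $H^*(F')_\kappa$ with the $\delta$ complexes
$$\CC[\eta_j]/(\eta_j^2)\to\CC,\qquad1\mapsto1-\zeta_j,\quad\eta_j\mapsto0 .$$
Each of these maps is surjective with kernel $\CC\eta_j$. Thus $\alpha^*$ identifies $H^*(F)_\kappa$ with $H^*(F')_\kappa\cdot\eta_1\cdots\eta_\delta$, and $\beta_*$ maps this space isomorphically onto $H^*(F')_\kappa$.
\end{proof}

\end{document}
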